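\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pp}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rk}[thm]{Remark}
\newcommand{\A}{\mathbf A}\newcommand{\Q}{\mathbf Q}\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}\newcommand{\F}{\mathbf F}\newcommand{\TT}{\mathbb T}
\newcommand{\OO}{\mathcal O}\newcommand{\G}{\mathcal G}\newcommand{\X}{\mathcal X}
\newcommand{\NN}{\mathcal N}\newcommand{\p}{\mathfrak p}\newcommand{\q}{\mathfrak q}
\newcommand{\n}{\mathfrak n}\newcommand{\m}{\mathfrak m}\newcommand{\PP}{\mathfrak P}
\newcommand{\rhobar}{\overline\rho}\newcommand{\tld}{\widetilde}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sym}{\operatorname{Sym}}\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\mathrm{Ad}}\newcommand{\Lie}{\operatorname{Lie}}\newcommand{\vol}{\operatorname{vol}}

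\title{Integral period relations on quaternionic Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove the Ichino--Prasanna conjecture, an integral form of Shimura's period relations, for Hilbert newforms of parallel weight two and squarefree level, at totally split primes $p$ where the residual representation has large image, is minimally ramified, and is locally indecomposable. That is, the Petersson norms of the integrally normalized Jacquet--Langlands transfers factor, up to $p$-adic units, into contributions of the real places. For a semistable elliptic curve $E$ over a totally real field we identify the factors with N\'eron periods, and obtain the $p$-part of the Bloch--Kato formula for $L(\Sym^2E,2)$.
\end{abstract}

\section{Introduction.}

Let $F$ be a totally real field of degree $d\ge2$. Let $\Pi$ be the automorphic representation of $\PGL_2(\A_F)$ generated by a Hilbert newform of parallel weight two and squarefree level $\n$, and let $\Sigma_\Pi$ consist of the real places and the primes dividing $\n$. Let $B/F$ be a quaternion algebra whose ramification set $\Sigma_B$ lies in $\Sigma_\Pi$, and let $J(B)$ be its set of split real places. The newform transfers to a holomorphic form $f_B$ of top degree on the Shimura variety $Y_B$ of $B^\times/F^\times$ with Eichler level, which has dimension $|J(B)|$.

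Fix a prime $\PP$ of $\overline\Q\subset\C$ above $p$, with complex conjugate $\PP^c$. Write $x\sim y$ if $x/y$ is algebraic and is a unit at $\PP$ and $\PP^c$. Scale $f_B$ to be integral and primitive at both primes, and put
\[
q_B=(2\pi)^{-2|J(B)|}\int_{Y_B}|f_B\wedge\overline f_B|.
\]
For definite $B$ the integral is a weighted sum. For $B=M_2(F)$ the Rankin--Selberg method gives $q_B\sim\Lambda(1,\Pi,\Ad)$, the completed adjoint $L$-value.

\paragraph{}
Shimura \cite{Sh} conjectured that, modulo algebraic numbers, $q_B$ is a product of factors indexed by $J(B)$. Harris \cite{Ha} proved this under a local hypothesis, which Yoshida \cite{Yo} relaxed. The integral version is due to Ichino and Prasanna \cite[Conjecture A]{IP}. It asks for constants $c_v$, $v\in\Sigma_\Pi$, such that
\[
q_B\sim\Lambda(1,\Pi,\Ad)\Big/\prod_{v\in\Sigma_B}c_v\qquad\text{for all }B.
\]
They also predict that $c_v$ measures level lowering when $v$ is finite (Conjecture B), and is a N\'eron period when $v$ is real and $\Pi$ comes from an elliptic curve (Conjecture C).

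Most of what is known concerns varieties of dimension at most one. Over $\Q$, the case of elliptic curves follows from the work of Ribet and Takahashi \cite{RT}, and Prasanna \cite{Pr} proved one divisibility in higher weight. Over any $F$, patching controls $q_B$ for definite $B$ \cite{Di,Man}, and Faltings' isogeny theorem compares Shimura curves. Canonical periods have been compared under quadratic base change in \cite{TU,LX}. In higher dimension, \cite{IP} reduces Conjecture A to an open statement about theta lifts, and \cite{IP2} constructs rational Hodge classes linking algebras with the same set $J(B)$. The algebraic cycles that should explain the factorization are not known to exist.

\paragraph{}
Let $\rhobar:G_F\to\GL_2(\overline\F_p)$ be attached to $\Pi$ and $\PP$. We assume throughout:
\begin{enumerate}
\item[(H1)] $p\geq7$ splits completely in $F$ and is prime to $\n$;
\item[(H2)] the image of $\rhobar$ contains $\SL_2(\F_p)$;
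\item[(H3)] $\rhobar$ is ramified at every prime dividing $\n$;
\item[(H4)] $\rhobar|_{G_{F_\p}}$ is indecomposable for every $\p\mid p$;
\item[(H5)] $\n\ne1$ or $d$ is even.
\end{enumerate}
Let $\eta$ be the congruence number of $\Pi$ at level $\n$ (see \S\ref{sec:twolemmas}).

\begin{thm}\label{thm:A}
There are positive real numbers $c_v$, indexed by the real places of $F$, such that for every $B$ with $\Sigma_B\subset\Sigma_\Pi$
\[
q_B\ \sim\ \eta\prod_{v\in J(B)}c_v\ \sim\ \Lambda(1,\Pi,\Ad)\Big/\prod_{v\in\Sigma_B,\ v\mid\infty}c_v .
\]
\end{thm}

This is Conjecture A at $\PP$. The constants at finite places are units, as Conjecture B predicts under (H3). Our second result is Conjecture C at $p$, together with its consequence for the adjoint motive.

\begin{thm}\label{thm:E}
Suppose that $\n\neq 1$ and that $\Pi$ is attached to an elliptic curve $E/F$. Let $\omega_E$ generate the N\'eron differentials at the primes above $p$, and put $\Omega_v=\int_{E(\overline F_v)}|\omega_E\wedge\overline\omega_E|$. Then one can take $c_v=(2\pi)^{-2}\Omega_v$, and
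\[
\frac{L(\Sym^2E,2)}{\pi^d\prod_{v\mid\infty}\Omega_v}\ \sim\ \#H^1_f\big(F,\mathrm{ad}^0T_pE\otimes\Q_p/\Z_p\big).
\]
\end{thm}

Over $\Q$ the last formula is contained in \cite{DFG}. Theorem \ref{thm:E} identifies the canonical automorphic period with the N\'eron period. This comparison is needed to put formulas of Birch and Swinnerton-Dyer type over totally real fields, such as that of \cite{Li}, into their classical form.

\begin{rk}
The conjectures of \cite{IP} also cover other weights and levels, and primes that fail (H1)--(H5). We do not treat those cases. Our measures are fixed by the integral above; we do not invert the class number of $F$, as \cite{IP} does.
\end{rk}

\paragraph{}
We now describe the proof. Take three quaternion algebras with trivial product in the Brauer group, such that each real place splits in exactly one of them. The theta kernel of \cite{IP} is then holomorphic in all three variables. It is the pullback of Riemann's theta function along a family of abelian varieties of Mumford's type \cite{Mu1}, so it is integral. By the Rallis inner product formula, this gives one divisibility between periods. The opposite divisibility amounts to showing that the Hecke algebra acts faithfully on the kernel modulo $p$. When one algebra is $M_2(F)$ this can be read off from $q$-expansions, as in \cite{Em}. In general there are no cusps.

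We replace cusps by supersingular points, in the manner of Serre \cite{Se}. Triples with different signatures can have the same supersingular points, and their kernels are then the same Taylor coefficient of the same theta function. This lets us move real places from one algebra to another, but only if the algebras are allowed to ramify above $p$, where $\Pi$ does not transfer. So we first prove the period relations for a congruent representation that is supercuspidal above $p$. We then return to $\Pi$ using the fact that the two Hecke algebras have the same reduction. Tame types are compared through their special fibres in other settings in \cite{EGS,DL}.

In \S\ref{sec:prelim} we set up the Hecke modules, and in \S\ref{sec:theta} we construct the kernels. The supersingular comparison is in \S\ref{sec:ss}, and the theorems are deduced in \S\ref{sec:periods}.

\subsection{Notation and conventions.}
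Put $k=\overline\F_p$. We work over a sufficiently large finite extension $\OO$ of $W(k)$, with uniformizer $\varpi$, and algebraic numbers are mapped to it using $\PP$. The prime $\PP$ matches each real place $v$ with a prime $\p_v\mid p$. The embeddings of $F$ and the Hecke eigenvalues that occur are real. So $\PP^c$ gives the same matching and satisfies the same hypotheses, and every integrality statement proved at $\PP$ also holds at $\PP^c$.

We write $N$ for reduced norms, $B^1$ for the norm one group, $\A$ for the ad\`eles of $F$, and $\A_f^p$ for the finite ad\`eles away from $p$. Finite subgroups of $B^\times/F^\times$ have order prime to $p$, by (H1). The mod $p$ cyclotomic character is $\varepsilon$, and $\varepsilon_2$ is a fundamental character of level two.

\tableofcontents

\section{Preliminaries on automorphic forms.}\label{sec:prelim}

\subsection{Igusa towers.}\label{sec:igusa}
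Call $B$ \emph{admissible} if its finite discriminant divides $\n p$ and it is split at $\p_v$ for all $v\in J=J(B)$. Let $X_B$ be the tower of varieties $B^1(F)\backslash(\mathfrak H^J\times B^1(\A_f))/K$, where $K$ is $\SL_2(\Z_p)$ at $\p_v$ for $v\in J$ and varies at all other places. If $J$ is empty, this is a profinite set. Otherwise it is a connected component of a unitary Shimura variety for a CM extension in which the primes above $p$ split. This gives the following standard facts \cite{Ca,HT,TX}.

The tower has a smooth model $\X_B$ over $W(k)$ with \'etale transition maps. For $v\in J$ it carries an equivariant $p$-divisible group $\G_v$, of height two and dimension one, whose Tate module is the standard local system. The product of the $\G_v$ is versal. If $\omega_v$ is the Hodge bundle of $\G_v$, then $\Omega^1=\bigoplus\omega_v^2$. A point of the special fibre is \emph{supersingular} if all the Hasse invariants $h_v$ vanish there. Such points exist, and there are finitely many at each level.

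The Igusa tower classifies trivializations of the connected parts of the $\G_v$ over the ordinary locus. On it, $\omega_v$ has a canonical generator $a_v$, with $a_v^{p-1}=h_v$ modulo $p$ and $a_v^2=dt_v/t_v$ in Serre--Tate coordinates \cite{Ka2}. Let $n(b)$ denote the upper unipotent matrices. A holomorphic form of weight two fixed by $n(\Z_p)$ at each $\p_v$, $v\in J$, restricts to $G\cdot\bigwedge dt_v/t_v$ on the generic fibre of this tower. We call it \emph{integral} if the function $G$ is, and we identify its reduction with that of $G$. For a form of level $\SL_2(\Z_p)$ at these primes, this is the same as integrality on $\X_B$. We use two properties of $\theta_v=t_v\,\partial/\partial t_v$.

\begin{enumerate}
\item[(a)] For $b\in p^{-1}\Z_p$, the element $n(b)$ at $\p_v$ multiplies $t_v$ by a $p$-th root of unity \cite{Ho}. For $\xi:\Z/p\to\OO$, a linear combination of these operators therefore multiplies $t_v^n$ by $\xi(n)$. It preserves integrality and reduces to $\xi(\theta_v)$.
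\item[(b)] Say that a mod $p$ function $G$ has weight $(k_v)$ if $G\prod a_v^{k_v}$ extends to a section of $\bigotimes\omega_v^{k_v}$ on the special fibre. Then $\theta_vG$ has weight $k_v+p+1$ at $v$, and the same weights as $G$ elsewhere. Its value at a supersingular point is $k_vb_v$ times that of $G$, where $b_v\ne0$ depends only on $\G_v$. This is Katz's computation \cite{Ka1} on the deformation space of $\G_v$.
\end{enumerate}

\subsection{A cuspidal type.}\label{sec:type}
Let $\chi$ be the character of $\F_{p^2}^\times$ of order $p+1$ that reduces to $z\mapsto z^{p-1}$. Let $\sigma$ be the corresponding cuspidal representation of $\PGL_2(\F_p)$. Its reduction has constituents $1$ and $\Sym^{p-3}\otimes\det$. Let $\tau$ be the depth zero supercuspidal representation of $\PGL_2(\Q_p)$ containing $\sigma$. It is unchanged if $\PP$ is replaced by $\PP^c$.

Let $Q$ be a quaternion algebra over $\Q_p$, with maximal order $R$, and let $\tau_Q$ be the transfer of $\tau$. If $Q$ is split, let $y\in\sigma\subset\tau_Q$ be a unit vector fixed by the diagonal torus. Otherwise, let $y$ be a unit $\chi$-eigenvector for $R^\times$. (The $\chi^{-1}$-eigenvector is its translate by a uniformizer.) Put $\phi_Q(\gamma)=1_{R^\times}(\gamma)\langle\gamma y,y\rangle$. This function is integral, and for $\gamma\in R$ we have, modulo $\varpi$,
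\begin{equation}\label{eq:phi}
\phi_Q(\gamma)\equiv1_{R^\times}(\gamma)\quad(Q\text{ split}),\qquad\qquad N(\gamma)\phi_Q(\gamma)\equiv\iota(\gamma)^2\quad(Q\text{ division}),
\end{equation}
where $\iota:R\to k$ is a ring homomorphism. For the first congruence, let $e$ be the projector onto torus invariants. Then $\langle\gamma y,y\rangle$ is the trace of $\gamma e$ on $\sigma$, and $e$ kills $\Sym^{p-3}\otimes\det$. The second congruence is the identity $z^{p+1}z^{p-1}=(z^p)^2$.

\subsection{Hecke modules.}
Let $S$ be a set of primes above $p$. Let $\mathcal P_S$ be the set of weight two cuspidal representations $\Pi'$ of $\PGL_2(\A)$ that have residual representation $\rhobar$ and conductor $\n$ away from $S$, and are isomorphic to $\tau$ at the primes in $S$. Let $T_S\subset\prod_{\mathcal P_S}\OO$ be the algebra generated by the operators $T_\q$, $\q\nmid2\n p$.

Let $B$ be admissible and split at the primes above $p$ outside $S$. Choose an Eichler order that has reduced discriminant $\n$ away from $p$ and is maximal at $p$. In the transfer of each $\Pi'$ we single out a line, as follows. Take the lowest weight vectors at $J(B)$, and the vectors fixed by the units of the order away from $S$. At $\p_v\in S$, take the $\Gamma_0(p^2)$-newvector if $v\in J(B)$, and $y$ otherwise. Let $M_B^S$ be the lattice of those forms in the sum of these lines all of whose $B^\times(\A_f^p)$-translates have integral restriction to $B^1(\A)$. Then $M_B^S[1/p]$ is free of rank one over $T_S[1/p]$.

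For a primitive form in one of these lines, define $q_B(\Pi')$ as $(2\pi)^{-2|J(B)|}\vol(Y_B)$ times the mean square of its pointwise norm. This agrees with the definition in the introduction. By weak approximation, any two sets of local choices differ by conjugation by $B^\times(F)$ and translation by $B^\times(\A_f^p)$, so they give isomorphic modules and equivalent periods. We omit $S$ when it is empty. When $S$ contains all primes above $p$, we write $\tld T$ and $\tld M_B$.

Let $\TT$ be the tensor product over $\OO$ of the spherical Hecke algebras of $\SL_2(F_\q)$ for $\q\nmid2\n p$, and let $\m$ be the maximal ideal given by $\rhobar$.

\begin{lemma}\label{lem:res}
\begin{enumerate}
\item The map $\TT\to T_S$ is surjective.
\item Restriction to any coset $B^1(\A)g$, $g\in B^\times(\A_f^p)$, is injective on $M_B^S/\varpi$. It preserves the mean square of a form in one of our lines.
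\item Consider the weight two forms on $B^1(\A)$ that satisfy the restrictions of the local conditions above. Their $\m$-component is the restriction of $M_B^S[1/p]$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\rho$ be the Galois representation over $T_S$. The image of $\TT$ contains the $T_\q^2$, hence $\tr\rho(g)^2$ for all $g$. By Hensel's lemma it contains $\tr\rho(g)$ whenever this is a unit. Otherwise, use (H2) to choose $h$ with $\rhobar(h)\in\SL_2(\F_p)$ such that $\tr\rho(h)$ and $\tr\rho(gh)$ are units. The identity $\tr\rho(g)\tr\rho(h)=\tr\rho(gh)+\det\rho(h)\tr\rho(gh^{-1})$ shows that $\tr\rho(gh^{-1})$ is a unit, and then that $\tr\rho(g)$ is in the image.

(2) The kernel is $\TT$-stable, so if it is nonzero it contains an eigenform. The vanishing of a form on the coset of $g$ depends only on the image of $N(g)$ in a ray class group, and $T_\q$ shifts this class by $\q$. By (H2), every class contains a prime $\q$ whose eigenvalue is a unit. So the eigenform vanishes on all cosets. For the second assertion, the mean of $|f|^2$ over the coset is a sum of means of $|f|^2\cdot\epsilon\circ N$ over characters $\epsilon$ with $\epsilon^2=1$. The terms with $\epsilon\ne1$ vanish, because $\Pi'\not\cong\Pi'\otimes\epsilon$ by (H2).

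(3) The component is cuspidal, so it is spanned by restrictions from weight two representations $\Pi'$ of $B^\times(\A)$ with central character of finite order \cite{LL}. Their residual representations are twists of $\rhobar$. After twisting, we may assume that they equal $\rhobar$. The central character then has $p$-power order, and a further twist makes it trivial.

At each finite place, $\Pi'$ is a twist of a representation of the required kind by a character that is at most quadratic on inertia. (At a prime dividing $\n$, (H3) excludes twists of unramified representations.) Away from $p$ this character is unramified, because $\rhobar$ is unipotent on inertia. Above $p$, the possible semisimplifications on inertia are $1\oplus\varepsilon$, $\varepsilon_2\oplus\varepsilon_2^p$ and $\varepsilon_2^{2p-1}\oplus\varepsilon_2^{2-p}$, by \cite[Theorem 1.4]{Sa}. The twist of either of the first two by $\varepsilon^{(p-1)/2}$ is not on this list. Hence $\Pi'$ comes from $\mathcal P_S$. Finally, the local conditions for $B^1$ cut out the same line in $\Pi'$ as those for $B^\times$.
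\end{proof}

\begin{pp}\label{pp:TW}
The quotient $\overline T=T_S/\varpi$ of $\TT$ is independent of $S$, and each $T_S$ is a complete intersection. If $D$ is definite and admissible, and $S$ is its set of ramified primes above $p$, then $M_D^S$ is free of rank one over $T_S$.
\end{pp}
\begin{proof}
We use the Taylor--Wiles method in the form of \cite{Di,Ki1}. Suppose that all the local deformation rings are formally smooth and that the module of forms on $D$ is nonzero. The patched module is then maximal Cohen--Macaulay of rank one over a power series ring, hence free. It follows that $T_S$ is the global deformation ring, that it is a complete intersection, and that $M_D^S$ is free.

The local rings are formally smooth at the primes dividing $\n$ by (H3), and at the primes $\p\notin S$ above $p$ by Fontaine--Laffaille theory. At $\p\in S$ they are formally smooth by (H4) and \cite[Theorem 6.23]{Sa}. By (H5), there is a definite admissible $D_0$ that is split above $p$. So the method applies to $D_0$ with $S$ empty.

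For general $S$, the module $M_{D_0}^S$ consists of forms with coefficients in a lattice in $\bigotimes_{\p\in S}\sigma$. A constituent of the reduction involving $\Sym^{p-3}\otimes\det$ at $\p$ cannot contribute at $\m$. Indeed, it would give $\rhobar|_{G_{F_\p}}$ a crystalline lift with Hodge--Tate weights $(1,p-1)$. By Fontaine--Laffaille theory this is impossible for a flat indecomposable representation of determinant $\varepsilon$. Thus $M_{D_0}^S/\varpi\cong M_{D_0}/\varpi$. So $M_{D_0}^S$ is cyclic, hence free over $T_S$, and $T_S/\varpi=T/\varpi$. In particular $\mathcal P_S$ is nonempty, and the method applies to every $D$.
\end{proof}

\subsection{Two lemmas.}\label{sec:twolemmas}
For the homomorphism $\lambda:T_S\to\OO$ attached to $\Pi'$, let $\eta(\Pi')$ be a rational power of $p$ that generates $\lambda(\mathrm{Ann}\ker\lambda)$. We put $\eta=\eta(\Pi)$. If $D$ is definite and split above $p$, then $M_D$ is free and its Petersson pairing is perfect. Therefore
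\begin{equation}\label{eq:def}
q_D\sim\eta .
\end{equation}

Let $M_1,M_2,M_3$ be modules of the form $M_B^S$. An element $\Theta\in M_1\otimes_\OO M_2\otimes_\OO M_3$ is \emph{balanced} if the three actions of $T_S$ on it agree. We then write $\Theta=\sum_{\Pi'}\alpha(\Pi')f_1\otimes f_2\otimes f_3$, with $f_i$ primitive eigenvectors. We call $\Theta$ \emph{primitive} if $\overline T$ acts faithfully on its reduction.

\begin{lemma}\label{lem:alg}
If $\Theta$ is primitive, then the $M_i$ are free over $T_S$. If the $M_i$ are free, then $\alpha(\Pi')\eta(\Pi')\in\OO$, and this number is a unit if and only if $\Theta$ is primitive.
\end{lemma}
\begin{proof}
A faithful module over the Gorenstein Artinian ring $\overline T$ contains a free one. Comparing lengths gives the first claim.

For the second, identify each $M_i$ with $\mathrm{Hom}_\OO(T_S,\OO)$. This module has a generator $\sum_\lambda u_\lambda\eta_\lambda^{-1}\lambda$, where the $u_\lambda$ are units and $\eta_\lambda$ is the congruence number, and its primitive eigenvectors are the $\lambda$. Balanced tensors are the trilinear forms on $T_S$ that factor through multiplication. They form a saturated submodule, free on $\sum u_\lambda\eta_\lambda^{-1}\lambda^{\otimes3}$. If $\Theta$ is $u$ times this generator, then it is primitive exactly when $u$ is a unit in the local ring $T_S$.
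\end{proof}

\begin{lemma}\label{lem:ssres}
Let $f$ be a nonzero mod $p$ form of parallel weight two on $\X_{M_2(F)}$, and let $x$ be a supersingular point. Then $f(xh)\ne0$ for some $h\in\SL_2(\A_f^p)$.
\end{lemma}
\begin{proof}
The strata $Z_I=\{h_v=0:v\in I\}$ are smooth, and proper for $I\neq\emptyset$. Each of their components contains a supersingular point, and $\omega_v$ is torsion on $Z_I$ for $v\in I$ \cite{GO}.

We claim that no component of $Z_I$ has a nonzero form whose weight is negative at some $v\notin I$. Given one, pick $w\notin I\cup\{v\}$, divide by the largest possible power of $h_w$, and restrict to a component of $Z_{I\cup\{w\}}$ on which the result is nonzero. Repeating this, we reach a proper curve on which $\omega_v$ has positive degree and the other $\omega_w$ are torsion. This is a contradiction.

Now suppose that $f$ is nonzero on a component of $Z_I$, and let $v\notin I$. Then $f$ does not vanish identically along $h_v=0$, since $f/h_v$ would have weight $3-p$ at $v$. By induction, $f$ is nonzero at some supersingular point.

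It remains to see that $\SL_2(\A_f^p)$ is transitive on these points. Two supersingular Hilbert--Blumenthal varieties are $F$-linearly isogenous. Totally positive elements are norms from their endomorphism algebra, so there is a quasi-isogeny that preserves the polarizations. It has height zero on each one-dimensional formal group $\G_v$, so it is prime to $p$.
\end{proof}

\section{Theta kernels.}\label{sec:theta}

\subsection{Triples.}\label{sec:triples}
A \emph{triple} consists of admissible algebras $B_1,B_2,B_3$, with trivial product in the Brauer group, such that the sets $J(B_i)$ partition the real places. At most one of them is $M_2(F)$, and if so we put it first. Write $B_1\otimes B_2\otimes B_3=\mathrm{End}_F(W)$. The product of the standard involutions comes from a symplectic form on the $8$-dimensional space $W$, which is preserved by $H=B_1^1\times B_2^1\times B_3^1$.

At each place $w$ we distinguish an index $i$ with $B_i$ split at $w$. If $w=v$ or $w=\p_v$, it is the index with $v\in J(B_i)$. Otherwise it is the least possible one. Choose an identification $W_w=F_w^2\otimes Q_w$, where $Q_w$ is a quaternion algebra, $B_i$ acts on the first factor, and the other two algebras act by left and right multiplication. The Weil representation is then realized on the Schwartz space of $Q_w$. The element $n(b)$ of $B_i^1$ acts by $\psi_w(bN\gamma)$, and the other two groups act by translations. We scale the identification so that $\psi_w$ has conductor $\OO_{F_w}$ when $w$ is finite. These actions extend to the doubled groups, so they are given by Kudla's splitting \cite{Ku}, and theta functions are left invariant under $H(F)$.

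For finite $w$, let $R_w\subset Q_w$ be an Iwahori order if $w\mid\n$ and $Q_w$ is split, and a maximal order otherwise. Let $\phi$ be the product of the functions $1_{R_w}$ and of the Gaussians at the real places, scaled to have norm one. Let $\tld\phi$ be obtained by replacing $1_{R_\p}$ with $\phi_{Q_\p}$ at every $\p\mid p$. Their theta functions $\vartheta_\phi$ and $\vartheta_{\tld\phi}$ are holomorphic of weight two in each variable. The three actions of $\TT$ on them agree, by Eichler's commutation relation.

We abbreviate $Q_{\p_v}$ and $R_{\p_v}$ to $Q_v$ and $R_v$. Call $v$ \emph{split} or \emph{ramified} according as $Q_v$ is, and let $r$ be the number of ramified $v$. We use $\phi$ only when $r=0$.

We also need the local components of $\phi_Q$. By \cite[\S\S4, 13]{JL}, sending $\xi\otimes\overline{y'}\otimes y''$ to $|N\gamma|^{-1}\xi(N\gamma)\langle\gamma y'',y'\rangle$ defines an equivariant map from $\tau\otimes\overline\tau_Q\otimes\tau_Q$ to the Weil representation, where $\tau$ is taken in its Kirillov model. So $\phi_Q$ is the image of $1_{\Z_p^\times}\otimes\overline y\otimes y$, and $1_{\Z_p^\times}$ is the newvector. Each of these three vectors generates an irreducible representation of the norm one group.

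\subsection{The abelian scheme.}
Put $\X=\X_{B_1}\times\X_{B_2}\times\X_{B_3}$. It has relative dimension $d$ and carries one group $\G_v$ for each real place $v$. A complex point of $\X$ puts a polarized Hodge structure on $W$. Using the lattices $\Z_p^2\otimes R_v$, we obtain a family $A'$ of polarized abelian varieties of dimension $4d$, up to prime-to-$p$ isogeny, with an action of $\OO_F$.

\begin{lemma}\label{lem:extend}
After enlarging $\OO$, the family $A'$ extends to an abelian scheme on $\X_\OO$. There are $H(\A_f^p)$-equivariant isomorphisms $A'[\p_v^\infty]\cong\G_v\otimes R_v$.
\end{lemma}
\begin{proof}
Over $\C$, the Tate module at $\p_v$ is $T\G_v\otimes R_v$, and the Tate module away from $p$ is the local system given by $W$. The definite $B_i$ act on $A'$ by endomorphisms. At each finite place, these identifications are unique up to a scalar among those that commute with these endomorphisms. The family is given by a morphism of Shimura varieties, so it descends to a finite extension of $\OO[1/p]$. The Weil pairings show that the Galois group changes the identifications only by signs, and these disappear over the unique quadratic extension.

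Work at a fine level, and let $\X'$ be the normalized closure of the graph of the moduli map. The prime-to-$p$ tower is \'etale, so $\X'\to\X_\OO$ is proper by the N\'eron--Ogg--Shafarevich criterion. By Tate's theorem, the isomorphism of $p$-divisible groups extends over $\X'$. Hence $\det\omega_{A'}$ is pulled back from $\X_\OO$. It is also ample on the fibres of $\X'\to\X_\OO$ \cite{FC}. These fibres are therefore finite, and $\X'=\X_\OO$ by Zariski's main theorem.
\end{proof}

Let $C_v\subset\G_v[p]$ be the connected part over the ordinary locus, and the kernel of Frobenius over the special fibre. Let $R_v^\vee$ be the dual of $R_v$ under the trace form. Over either locus, put
\[
A=A'\Big/\bigoplus_vC_v\otimes(R_v^\vee/R_v).
\]
Its lattice at $\p_v$ is $e_1\otimes R_v^\vee\oplus e_2\otimes R_v$. This lattice is self-dual, and its fixed vector in the Weil representation is $1_{R_v}$. So the polarization of $A$ is principal at $p$. On the Igusa tower, the formal group is $\widehat A=\prod_v\widehat{\mathbf G}_m\otimes R_v^\vee$, with character group $\prod_vR_v$.

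\subsection{Integrality.}\label{sec:integrality}
We recall the algebraic theory of theta functions \cite{Mu2,MB}. Consider abelian schemes $A$ over $\OO$-schemes, with a polarization principal at $p$ and a full symplectic level structure away from $p$, up to prime-to-$p$ quasi-isogeny. Let $L$ be the symmetric line bundle attached to the polarization, restricted to the $p$-divisible group. Its square is the pullback of the Poincar\'e bundle. The base carries a line bundle $\NN$ and an isomorphism $\NN^8\cong(\det\omega_A)^4$. Every $\OO$-valued Schwartz function $\phi^p$ away from $p$ gives a section $s(\phi^p)$ of $L\otimes\NN$. These objects are equivariant for the metaplectic group away from $p$. Over $\C$, the $s(\phi^p)$ are Riemann's theta functions with characteristics, and the isomorphism has constant norm, depending only on the dimension.

If $A$ is ordinary, then $L|_{\widehat A}$ has a unique symmetric trivialization compatible with its cubical structure \cite{MT}. By uniqueness, it agrees on torsion points with the analytic trivialization. So on the Igusa tower $s(\phi^p)$ is an $\NN$-valued measure $\mu$ on $\prod R_v$. Its value at a torsion point is the theta function for $1_{\prod R_v}$ multiplied by the corresponding additive character. By linearity, $\int\phi_p\,d\mu$ is the theta function of $\phi^p\otimes\phi_p$ for every locally constant $\phi_p$ on $\prod R_v$.

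It remains to identify $\NN$ with $\Omega^d_\X$. The Kodaira--Spencer map is a quadratic form on the $v$-component of $\omega_A$, with values in $\omega_v^2$. By Lemma \ref{lem:extend} and \cite{Ka2}, on the Igusa tower it is $N(\gamma)\,dt_v/t_v$ on $R_v$, up to a constant unit. The discriminant of $R_v$ is a unit if $v$ is split, and $p^2$ times a unit otherwise. So $p^{-2r}$ times the product of the discriminants is an integral isomorphism $(\det\omega_A)^2\cong(\Omega^d)^4$. This gives an isomorphism $\NN^8\cong(\Omega^d)^8$, whose generic fibre is defined over $\overline\Q$.

On the other hand, the automorphic description gives an equivariant holomorphic isomorphism $\NN\cong\Omega^d$. Both isomorphisms have constant norm. Hence a constant multiple $j$ of the second has eighth power equal to the first. It follows that $j$ is algebraic, and is an integral isomorphism over the Igusa tower. The constant has absolute value $c\,p^{-r/2}$, where $c$ depends only on $F$, because the real Hodge structure at each $v$ is the same for all triples. We define
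\[
\Theta(\phi^p\otimes\phi_p)=j\Big(\int\phi_p\,d\mu\Big).
\]
This form is integral whenever $\phi^p$ and $\phi_p$ are $\OO$-valued. Let $\Theta$ and $\tld\Theta$ be the $\m$-components of $\Theta(\phi)$ and $\Theta(\tld\phi)$. They are integral too, since the projector is given by an element of $\TT$.

\subsection{The inner product formula.}

\begin{pp}\label{pp:rallis}
The forms $\Theta$ and $\tld\Theta$ are balanced elements of $\bigotimes M_{B_i}$ and $\bigotimes\tld M_{B_i}$, respectively. In both cases their coefficients satisfy
\[
|\alpha(\Pi')|^2\,q_{B_1}(\Pi')\,q_{B_2}(\Pi')\,q_{B_3}(\Pi')\ \sim\ C(\Pi')\,z^r,
\]
where $C(\Pi')>0$ and $z>0$ do not depend on the triple.
\end{pp}
\begin{proof}
We write $\phi$ for either test function. We use the following result, which is \cite[Theorem 1 and Chapter 4]{IP} if $B_1\ne M_2(F)$, and is the case of Shimizu's lift otherwise (see \cite[\S6]{GI}). Let $f$ be a pure tensor in the transfer of $\Pi'$ to $B_1$. The integral $\vartheta_\phi(f)$ of $\vartheta_\phi$ against $\overline f$ over $B_1^1$ is the restriction of an element of $\Pi'_{B_2}\otimes\Pi'_{B_3}$. With Tamagawa measures, and for a large finite set of places $P$,
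\[
\frac{\|\vartheta_\phi(f)\|^2}{\|f\|^2}=2^e\,\frac{L^P(1,\Pi',\Ad)}{\zeta_F^P(2)^2}\prod_{w\in P}Z_w,\qquad
Z_w=\int_{B^1_{1}(F_w)}\langle h\phi_w,\phi_w\rangle\,\frac{\overline{\langle hf_w,f_w\rangle}}{\langle f_w,f_w\rangle}\,dh,
\]
where $e\in\Z$. The sources use similitude groups; by Lemma \ref{lem:res}(2), passing to norm one groups changes only $e$.

Together with Lemma \ref{lem:res} and the local conditions satisfied by $\phi$, this proves the first assertion. For $f=f_1$, the left side of the formula is $|\alpha|^2\prod\|f_i\|^2$, up to the normalization of $j$. It remains to compare the $Z_w$ for different triples.

If $\Pi'_w$ is unramified, the local data are the same for all triples. At $w\mid p$ this holds because $1_{R_w}$ is the vector fixed by the lattice $(\Z_p^2)^{\otimes3}$, whichever index is distinguished.

At all other places $\Pi'_w$ is square integrable. By Schur orthogonality, $Z_w$ is the squared norm of the $\Pi'_w$-isotypic part of $\phi_w$, divided by a formal degree. Formal degrees for compatible measures are preserved by the Jacquet--Langlands correspondence, and change by powers of $2$ on passing to norm one groups. The vector $\phi_w$ is itself isotypic at the real places, at $w\mid p$, and at those $w\mid\n$ with $Q_w$ division. At $w\mid p$ its norm depends only on whether $Q_w$ is split.

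Finally, let $w\mid\n$ with $Q_w$ split, and let $q$ be the residue cardinality. The Steinberg part of $1_{R_w}$ can be computed using the two translation actions, one fibre of $N$ at a time. If $n$ has valuation $m\ge0$, the elements of $R_w$ of norm $n$ form $2m+1$ double cosets of the Iwahori subgroup $I\subset\SL_2$. One has length $0$, and two have each length $1,\dots,m$. The Steinberg matrix coefficient is $\pm(-q)^{-l}$ on a coset of length $l$. So its pairing with this set is $\pm\vol(I)$, and its squared norm is $\vol(I)(q+1)/(q-1)$. Summing over $m$, we find that the Steinberg part accounts for the proportion
\[
(1-q^{-1})^2\cdot\frac{q-1}{q+1}\cdot\sum_{m\ge0}q^{-2m}=\Big(\frac{q-1}{q+1}\Big)^2
\]
of the squared norm of $1_{R_w}$.

By the mass formula, $\vol(Y_B)\sim\zeta_F(-1)\pi^{|J(B)|}\prod_{w\mid\n}(q_w\pm1)$, with a minus sign exactly when $B$ is ramified at $w$. In the product of the three volumes, the place $w$ contributes $(q+1)^3$ if $Q_w$ is split, and $(q+1)(q-1)^2$ otherwise. This exactly compensates for the proportion above. The remaining factors depend on the triple only through a constant to the power $r$.
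\end{proof}

\section{Supersingular points.}\label{sec:ss}

\subsection{The kernel as a Taylor coefficient.}
For an $\OO$-valued Schwartz function $\phi^p$, let $\overline\Theta(\phi^p)$ be the result of applying $\prod_v\theta_v$ to the reduction of $\Theta(\phi^p\otimes\tld\phi_p)$. By \S\ref{sec:igusa}(a) and the formula for the action of $n(b)$, applying $\theta_v$ has the effect of multiplying the test function by $N(\gamma_v)$, up to a unit. So (\ref{eq:phi}) gives, up to a unit,
\begin{equation}\label{eq:bar}
\overline\Theta(\phi^p)=\Big(\prod_{v\text{ split}}\theta_v\Big)\ j\Big(\int\prod_{v\text{ ramified}}\iota(\gamma_v)^2\,d\mu\Big).
\end{equation}

Let $v$ be ramified, and write $R_v=\Z_{p^2}\oplus\varpi_v\Z_{p^2}$ with $\varpi_v$ a uniformizer. On the special fibre,
\begin{equation}\label{eq:split}
A[\p_v^\infty]\cong(\G_v\otimes\Z_{p^2})\oplus(\G_v^{(p)}\otimes\varpi_v\Z_{p^2}).
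\end{equation}
The image of $\Lie A'$ in the $v$-part of $\Lie A$ is $\Lie\G_v\otimes(R_v/\varpi_v)$. It is the sum of two eigenlines for $R_v^\times$. On the Igusa tower, the invariant derivation along one of them multiplies the character $\gamma$ of $\widehat A$ by $\iota(\gamma)$, up to a constant unit. Call this line $e_v$. It is isomorphic to $\Lie\G_v$ and is defined on the whole special fibre.

Choose a cyclic subgroup $U_v\subset R_v^1$ of order $p+1$, acting on $R_v$ by either left or right multiplication. The group $U=\prod U_v$ acts on the polarized $p$-divisible group of $A$. Hence it acts on the Poincar\'e biextension, and on $L|_{\widehat A}$. Its order is prime to $p$, so locally on the base $L|_{\widehat A}$ has $U$-invariant trivializations. Using one that extends the rigidification at the origin, define
\[
\ell(\phi^p)=\Big(\prod_{v\text{ ramified}}\partial_{e_v}^2\Big)s(\phi^p)\,(0).
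\]
Two such trivializations differ by a $U$-invariant function. The group $U_v$ acts nontrivially on $e_v$ and on $e_v^2$, so all the derivatives of this function that occur in the Leibniz rule vanish at $0$. Thus $\ell(\phi^p)$ is a well-defined section of $\NN\otimes\bigotimes_{v\text{ ramified}}\omega_v^2$ on the special fibre. On the Igusa tower we may use the canonical trivialization, and there $\ell(\phi^p)$ is the integral in (\ref{eq:bar}). In particular, it does not depend on $U$. We write $\ell_x$ for its value at a point $x$.

\begin{lemma}\label{lem:value}
The function $\overline\Theta(\phi^p)$ has parallel weight $p+3$. Its value at a supersingular point $x$ is $\ell_x(\phi^p)$ times a nonzero constant independent of $\phi^p$.
\end{lemma}
\begin{proof}
Put $k_v=2$ if $v$ is split and $k_v=p+1$ if $v$ is ramified. By (\ref{eq:split}), $\det\omega_A\cong\bigotimes\omega_v^{2k_v}$ on the special fibre, compatibly with the canonical generators on the Igusa tower. The product of $j$ with $\prod_{v\text{ ramified}}h_v$ is an isomorphism $\NN\to\bigotimes\omega_v^{k_v}$ over the ordinary locus. By the construction of $j$, its eighth power is a constant multiple of $\NN^8\cong(\det\omega_A)^4$. By normality, it extends to an isomorphism on the whole special fibre.

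So the integral in (\ref{eq:bar}) has weight $2$ at the split places and $p+3$ at the ramified ones, and its value at $x$ is $\ell_x(\phi^p)$. Now apply \S\ref{sec:igusa}(b) at each split place.
\end{proof}

\subsection{Comparison of triples.}
Given a triple, let $D_i$ be the definite quaternion algebra obtained from $B_i$ by changing the invariants at $v$ and $\p_v$ for all $v\in J(B_i)$. A place $v$ is ramified exactly when all three $D_i$ are ramified at $\p_v$. Otherwise just one of them is, namely the one with $v\in J(B_i)$.

\begin{pp}\label{pp:compare}
Let $(B_i)$ and $(B_i^\circ)$ be triples with the same algebras $D_1,D_2,D_3$, and let $x$ and $x^\circ$ be supersingular points for them. There is a symplectic isomorphism $g:W\otimes\A_f^p\to W^\circ\otimes\A_f^p$, carrying each $B_i\otimes\A_f^p$ to $B_i^\circ\otimes\A_f^p$, such that $\phi^p\mapsto\ell_{x^\circ}(g\phi^p)$ is a nonzero multiple of $\ell_x$.
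\end{pp}
\begin{proof}
We first realize the $D_i$ as endomorphisms of $A_x$, by a counting argument of the kind used in \cite{Ki2}. Let $\Gamma_i\subset B_i^1(\A_f^p)$ be the stabilizer of the $i$-th coordinate of $x$, taken at maximal level above $p$. It is cocompact, because there are finitely many supersingular points at each level. It acts on $A_x$ by quasi-isogenies that preserve the polarization.

Consider the $F$-span of $\Gamma_i$ in $\mathrm{End}^0_F(A_x)$. Its action on the Tate module away from $p$ factors through $B_i$, so it has dimension at most four. It is stable under the Rosati involution, and it is noncommutative by cocompactness. So it is a totally definite quaternion algebra, isomorphic to $B_i$ away from $p$. By Lemma \ref{lem:extend}, it acts on $\G_v\otimes R_v$ through $\mathrm{End}^0\G_v$ if $v\in J(B_i)$, and through $B_i\otimes F_{\p_v}$ otherwise. Hence it is $D_i$. As $A_x$ is supersingular, counting dimensions gives $\mathrm{End}^0_F(A_x)=D_1\otimes D_2\otimes D_3$.

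The same holds for $x^\circ$. By the Skolem--Noether theorem, there is an $F$-linear quasi-isogeny $u:A_x\to A_{x^\circ}$ that intertwines the actions of each $D_i$. It matches the Rosati involutions, so it preserves the polarizations up to a totally positive scalar. Composing with an element of $D_1^\times$, we may assume that it preserves them. We are still free to compose $u$ with an element of
\[
\Delta=\Big\{(\delta_i)\in\prod D_i^\times:\ \prod N(\delta_i)=1\Big\}.
\]
This group is dense in the product of its completions above $p$. Indeed, one approximates $\delta_2$ and $\delta_3$ freely, and then applies the norm theorem and weak approximation for $D_1^1$.

We claim that, after such a change, $u$ is an isomorphism on $p$-divisible groups and carries each $e_v$ to $e_v^\circ$. By density, this can be checked one prime at a time. Write the rational covariant Dieudonn\'e module of $A_x[\p_v^\infty]$ as $V_1\otimes V_2\otimes V_3$, with $V_i$ the standard module for $D_i$ over $W(k)[1/p]$. Number the factors so that $v\in J(B_1)$. When $D_i$ is ramified at $\p_v$, let $(L_i^a)_{a\in\Z}$ be the chain of lattices in $V_i$ stable under its maximal order, with $L_i^{a+2}=pL_i^a$.

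If $v$ is split, the Dieudonn\'e lattice is $L_1^0\otimes L_2\otimes L_3$, where $L_2$ and $L_3$ are defined over $\Z_p$. The same description holds for $x^\circ$, and the completion of $\Delta$ is transitive on self-dual lattices of this form.

If $v$ is ramified, put $V^n=\sum_{a+b+c=n}L_1^a\otimes L_2^b\otimes L_3^c$. This filtration is determined, up to a shift, by the actions of the $D_i$. The lattices of $\G_v$ and $\G_v/C_v$ are $L_1^0$ and $L_1^{-1}$, and $\varpi_v^mR_v\otimes W(k)=\sum_{b+c=m}L_2^b\otimes L_3^c$. So the lattice of $A_x$ is
\[
L_1^0\otimes R_v+L_1^{-1}\otimes\varpi_vR_v=V^0 .
\]
This is symmetric in the three factors, and the shift is fixed by self-duality. Hence $u$ is already an isomorphism at $\p_v$. The Lie algebra is $V^0/V^1$. It is the sum of four lines $\mathrm{gr}^a\otimes\mathrm{gr}^b\otimes\mathrm{gr}^c$, indexed by the triples modulo $2$ with even sum, and each of $e_v$ and $u^{-1}e_v^\circ$ is one of them. An element of the completion of $\Delta$ preserves $V^0$, and shifts $(a,b,c)$ by the valuations of the $\delta_i$. These shifts permute the four lines transitively. This proves the claim.

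Now let $g$ be the map induced by $u$ on the level structures. Since $u$ is prime to $p$ and preserves polarizations, it identifies $s(\phi^p)$ with $s(g\phi^p)$. For each ramified $v$ there is an index $m$ such that $v$ lies in neither $J(B_m)$ nor $J(B_m^\circ)$. Take $U_v$ inside the completion of $D_m^1$, on both sides. Then $u$ also identifies the invariant trivializations, and the proposition follows.
\end{proof}

\subsection{The triples $(M_2(F),D,D)$.}
Fix $t_0\in\TT$ that lifts a generator of the socle of $\overline T$. We multiply it by an element acting as the $\m$-projector on the finitely many spaces of forms under discussion.

\begin{pp}\label{pp:base}
Let $D$ be definite and admissible, and consider $(M_2(F),D,D)$ with any choice of local identifications. Then $\tld\Theta$ is primitive. For every supersingular point $x$ there is $h\in H(\A_f^p)$ with $\ell_x(ht_0\phi^p)\ne0$, where $\phi^p$ is the part of $\phi$ away from $p$.
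\end{pp}
\begin{proof}
Choose an identification $W=F^2\otimes D$ that is close to the local ones at $p$. Away from $p$, the local identifications differ from it by an element of $\GL_2\times D^\times\times D^\times$. We may translate $\phi^p$ by $\SL_2(\A_f^p)$, and so assume that the first component is diagonal. The finite part of $\tld\phi$ is then $\gamma\mapsto\phi^0(a^{-1}\gamma b)$, up to a unit. Here $a,b\in D^\times(\A_f^p)$, and $\phi^0$ is the test function attached to one Eichler order of $D$. Up to a unit, the $\nu$-th Fourier coefficient of $\Theta(\tld\phi)$ is
\[
K_\nu(h_2,h_3)=\sum_{\gamma\in D,\ N\gamma=\nu}\phi^0(a^{-1}h_2^{-1}\gamma h_3b).
\]

By (H2), we can choose a totally positive $\nu$ such that $\nu N(a^{-1}b)$ generates a prime $\q\nmid2\n p$ with $T_\q\in\overline T^\times$. Let $S$ be the set of primes above $p$ that ramify in $D$. By (\ref{eq:phi}), the reduction of $\phi^0$ on elements of this norm is the kernel that defines $T_\q$ on $M_D^S/\varpi$. (We take the eigencharacters at $S$ opposite to those of $K_\nu$.) So for $f\in M_D^S/\varpi$, the weighted sum of $K_\nu(h_2,h_3)f(h_3b)$ over $h_3$ is a unit multiple of $(T_\q f)(h_2a)$.

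Suppose that $t\in\TT$ kills $\tld\Theta$ modulo $\varpi$. Then $T_\q tf$ vanishes on $D^1(\A)a$ for all $f$. By Lemma \ref{lem:res}(2) and Proposition \ref{pp:TW}, $t$ is zero in $\overline T$. Thus $\tld\Theta$ is primitive.

By Lemma \ref{lem:alg}, the three modules are free. So the reduction of $t_0\tld\Theta$ is $\tld f\otimes f_2\otimes f_3$, where each factor spans the $\m$-torsion of its module. By the $q$-expansion principle, we may take $\tld f$ to be the reduction of the normalized newform of any element of $\mathcal P_{\{\p\mid p\}}$. Its Fourier coefficients of index prime to $p$ agree with those of the reduction $f$ of the newform of $\Pi$. Therefore
\[
\overline\Theta(t_0\phi^p)=\Big(\prod_v\theta_v\Big)f\otimes f_2\otimes f_3 .
\]
By Lemma \ref{lem:ssres} and \S\ref{sec:igusa}(b), the first factor is nonzero somewhere on the $\SL_2(\A_f^p)$-orbit of any supersingular point. By weak approximation, $f_2$ and $f_3$ are nonzero on every $D^1(\A_f^p)$-orbit. We conclude by Lemma \ref{lem:value} and equivariance.
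\end{proof}

For a set $J$ of real places, let $B(J)$ be the algebra ramified exactly at $v$ and $\p_v$ for $v\notin J$. It is admissible.

\begin{pp}\label{pp:moved}
If $B_1=B(J)$ for some $J$, then $\tld\Theta$ is primitive.
\end{pp}
\begin{proof}
Here $D_1=B(\emptyset)$, which is ramified exactly at the real places and the primes above $p$. It follows that $D_2\cong D_3$, since the three $D_i$ have product $B(\emptyset)$ in the Brauer group. Call this algebra $D$. The triple $(M_2(F),D,D)$ has the same definite algebras.

Apply Proposition \ref{pp:compare} to these two triples. The distinguished index away from $p$ is $1$ in both, so we can use $g$ to transport the local identifications of the first to the second. By Proposition \ref{pp:base}, $\ell_x(ht_0\phi^p)\neq0$ for some $h$. By Lemma \ref{lem:value}, $\overline\Theta(t_0\phi^p)\ne0$. Hence $t_0\tld\Theta$ is nonzero modulo $\varpi$, and $\overline T$ acts faithfully on the reduction of $\tld\Theta$.
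\end{proof}

\section{Period relations.}\label{sec:periods}

\subsection{Change of type.}

\begin{thm}\label{thm:primitive}
For every triple, $\tld\Theta$ is primitive. If $r=0$, then $\Theta$ is primitive.
\end{thm}
\begin{proof}
Fix $\tld\Pi\in\mathcal P_{\{\p\mid p\}}$, which exists by Proposition \ref{pp:TW}. For admissible $B$, put $u(B)=q_B(\tld\Pi)\,z^{-r(B)/2}$, where $r(B)$ is the number of primes above $p$ that ramify in $B$. For a triple we have $\sum r(B_i)=2r$. Put $\beta=\alpha(\tld\Pi)\eta(\tld\Pi)$. Proposition \ref{pp:rallis} becomes
\begin{equation}\label{eq:u}
|\beta|^2\,u(B_1)u(B_2)u(B_3)\sim C',
\end{equation}
with $C'$ independent of the triple. If $\tld\Theta$ is primitive at $\PP$ and $\PP^c$, then $\beta\sim1$ by Lemma \ref{lem:alg}, and so $|\beta|^2\sim1$. We apply this to three families covered by Proposition \ref{pp:moved}.

First, the triples $(M_2(F),D,D)$ show that, up to $\sim$, the number $u(D)$ is the same for all definite admissible $D$.

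Next, let $B\ne M_2(F)$ be admissible, and put $J=J(B)$. The product of $B(J^c)$ and $B$ is represented by a definite admissible algebra $D$, and $(B(J^c),B,D)$ is a triple. It shows that $\tld M_B$ is free, and that $u(B)$ depends only on $J$ up to $\sim$. By the first family, the same is true for $B=M_2(F)$. Call this value $u(J)$.

Finally, for any partition $J_1,J_2,J_3$ of the real places, the algebras $B(J_i)$ form a triple. Hence $u(J_1)u(J_2)u(J_3)\sim C'$.

Now take an arbitrary triple. By (\ref{eq:u}) and the last two steps, $\beta\overline\beta\sim1$. The three modules are free, so $\beta$ is integral at $\PP$ and $\PP^c$ by Lemma \ref{lem:alg}. Thus $\beta$ and $\overline\beta$ are both integral at $\PP$, and so they are units there. By Lemma \ref{lem:alg} again, $\tld\Theta$ is primitive.

If $r=0$, then (\ref{eq:phi}) and \S\ref{sec:igusa}(a) give $\tld\Theta\equiv\big(\prod_v\theta_v^{p-1}\big)\Theta$ modulo $\varpi$, up to a unit. So an element of $\TT$ that kills the reduction of $\Theta$ also kills that of $\tld\Theta$. It is zero in $\tld T/\varpi=T/\varpi$, and therefore $\Theta$ is primitive.
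\end{proof}

\subsection{Proof of Theorem \ref{thm:A}.}
From now on, all algebras satisfy $\Sigma_B\subset\Sigma_\Pi$. Put $c(B)=q_B/\eta$. By Theorem \ref{thm:primitive}, Lemma \ref{lem:alg} and Proposition \ref{pp:rallis}, the product $c(B_1)c(B_2)c(B_3)$ is the same for all triples, up to $\sim$. By (\ref{eq:def}), $c(D)\sim1$ for definite $D$. Using a triple $(M_2(F),D,D)$, which exists by (H5), we obtain
\begin{equation}\label{eq:c}
c(B_1)c(B_2)c(B_3)\sim c(M_2(F)).
\end{equation}

If $\n\neq1$, every set of real places occurs as $J(B)$. If $\n=1$, the sets that occur are those of even cardinality. In both cases, the collection of sets that occur is closed under complements and disjoint unions.

Given $B$, choose $B'$ with $J(B')=J(B)^c$, and complete these two algebras to a triple. Its third member is definite. So $M_B$ is free over $T$, and $c(B)\sim c(M_2(F))/c(B')$ depends only on $J=J(B)$. Call it $c(J)$. For disjoint $J$ and $J'$, apply (\ref{eq:c}) to the partition $J$, $J'$, $(J\cup J')^c$. This gives
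\[
c(J)\,c(J')\sim c(J\cup J').
\]

If $\n\ne1$, put $c_v=c(\{v\})$. If $\n=1$ and $d=2$, take both $c_v$ to be the square root of $c(M_2(F))$. If $\n=1$ and $d\geq4$, put
\[
c_v^2=c(\{v,w\})\,c(\{v,w'\})\big/c(\{w,w'\}).
\]
Up to $\sim$, this does not depend on $w$ and $w'$, because the three partitions of a four-element set into pairs give the same product. It follows that $c_vc_w\sim c(\{v,w\})$.

In all cases $q_B\sim\eta\prod_{v\in J(B)}c_v$. The second formula of the theorem follows from $q_{M_2(F)}\sim\Lambda(1,\Pi,\Ad)$. \qed

\subsection{Proof of Theorem \ref{thm:E}.}
Fix a real place $v$ and an algebra $B$ with $J(B)=\{v\}$. The curve $Y_B$ has good reduction at $\p_v$. The $\m$-part of the module of invariant differentials on the N\'eron model of its Jacobian is $M_B$. By Faltings' theorem, the Jacobian has an optimal quotient isogenous to $E$. By (H2), the isogeny can be chosen of degree prime to $p$, so we may assume that the quotient is $E$.

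Let $\delta$ be the modular degree, so that the composite $E\to\mathrm{Jac}(Y_B)\to E$ is multiplication by $\delta$. Since $p$ is unramified and odd, Raynaud's exactness theorem applies \cite[Corollary 1.1]{Maz}. It shows that the pullback of $\omega_E$ is a primitive eigenvector of $M_B$, and that the restriction map $M_B\to\OO\omega_E$ is surjective. We have seen that $M_B$ is free over $T$. So the composite of these two maps is multiplication by $\eta$ times a unit, and $\delta\sim\eta$. Therefore
\[
q_B\sim(2\pi)^{-2}\delta\,\Omega_v\sim(2\pi)^{-2}\eta\,\Omega_v ,
\]
which proves the first assertion.

The archimedean factors give $\Lambda(1,\Pi,\Ad)\sim\pi^{-3d}L(\Sym^2E,2)$. So Theorem \ref{thm:A} for $B=M_2(F)$ reads
\[
L(\Sym^2E,2)\sim\eta\,\pi^d\prod_v\Omega_v .
\]
By the proof of Proposition \ref{pp:TW}, $T$ is a complete intersection, and it is the deformation ring for lifts that are flat above $p$ and minimally ramified elsewhere. By the numerical criterion \cite{Wi}, $\eta$ is the order of the corresponding Selmer group, up to a unit. Its local conditions are those of Bloch and Kato, by the local computations of \cite[\S2]{DFG}. \qed

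\end{document}
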